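\documentclass[a4paper,oneside]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{geometry}

\newcommand{\Hyp}{\mathbb{H}^3}
\newcommand{\Sph}{\widehat{\mathbb{C}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\Gamma}
\newcommand{\geod}{\mathrm{geod}}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\HDim}{Hdim}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Conjecture}

\begin{document}

\title{Round limit sets do not minimise the critical exponent of acylindrical hyperbolic 3-manifolds.}
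\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An acylindrical hyperbolic 3-manifold has a distinguished convex cocompact structure, whose convex core has totally geodesic boundary and whose limit set is a round Sierpiński carpet. A conjecture going back to R.~Canary, Y.~Minsky and E.~Taylor predicts that this structure has the smallest critical exponent. We disprove it, both globally and locally. For every $\epsilon>0$ we construct a compact acylindrical manifold whose round limit set has Hausdorff dimension greater than $2-\epsilon$, while another convex cocompact structure on the same manifold has a limit set of dimension less than $1.31$. In these examples the structure with totally geodesic boundary is not even a critical point of the dimension.
\end{abstract}

\section{Introduction}

The number of closed geodesics of a convex cocompact hyperbolic 3-manifold grows exponentially with their length. The rate of growth is the critical exponent $\delta$, which is also the Hausdorff dimension of the limit set \cite{Sullivan79}. Once the topology is fixed, $\delta$ becomes a function on a deformation space, and one would like to know where this function is smallest.

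For the product of a closed surface and an interval, the answer is the rigidity theorem of R.~Bowen \cite{Bowen79}: the minimum is attained exactly when the limit set is a round circle. For acylindrical manifolds there is an equally natural candidate, again recognised by the roundness of its limit set. This article shows that the candidate can be very far from the minimum.

\subsection{Manifolds with totally geodesic boundary}

Let $M$ be a compact, connected, orientable, hyperbolisable 3-manifold whose boundary is non-empty and contains no torus. By the work of W.~Thurston, $M$ is acylindrical if and only if it carries a hyperbolic metric with totally geodesic boundary. This metric is unique, by Mostow rigidity for the double of $M$. Attaching a Fuchsian end to each boundary component gives a complete structure $M_\geod$ on the interior of $M$. Its limit set is the complement of a union of round open discs with disjoint closures.

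The structure $M_\geod$ is one point of the space $\CC(M)$ of marked convex cocompact structures on the interior of $M$. This space is a complex manifold, parametrised by the Teichmüller space of $\partial M$, and the limit sets of any two of its points are quasiconformally equivalent.

\subsection{Known results on the critical exponent}

R.~Canary, Y.~Minsky and E.~Taylor \cite{CMT} introduced the infimum $D(M)$ of the dimensions of the limit sets of all complete hyperbolic structures on the interior of $M$, and they characterised the manifolds with $D(M)=1$. The following analogue of Bowen's theorem goes back to their work.

\begin{conjecture}
If $M$ is acylindrical, then $D(M)=\delta(M_\geod)$. Equivalently, $M_\geod$ maximises the bottom $\lambda_0$ of the spectrum of the Laplacian.
\end{conjecture}

The corresponding statement for the volume of the convex core is a theorem of P.~Storm \cite{Storm}. For the critical exponent, the closest result known to us is a recent one of S.~Douba, A.~Sambarino and F.~Vargas Pallete.

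\begin{theorem}\cite[Theorem 3.1(a)]{DSV}\label{th-DSV}
If $M_\geod$ is symmetric in the sense of \cite{DSV}, then it is a critical point of $\delta$, and the Hessian of $\delta$ at this point is positive definite on a subspace of at least half the real dimension of $\CC(M)$.
\end{theorem}

For the critical points of $\delta$ on quasi-Fuchsian space we refer to \cite{Bridgeman,BCS}.

\subsection{Statement of results}

Our main theorem produces a counterexample from any acylindrical manifold.

\begin{theorem}\label{th-main}
Let $N$ be a compact orientable hyperbolic 3-manifold with non-empty totally geodesic boundary, and let $\epsilon>0$. There is a compact orientable hyperbolic 3-manifold $M$ with non-empty totally geodesic boundary such that:
\begin{enumerate}
\item $\delta(M_\geod)>2-\epsilon$;
\item some point of $\CC(M)$ has critical exponent less than $\delta(N_\geod)+\epsilon$;
\item $M_\geod$ is not a critical point of $\delta$ on $\CC(M)$.
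\end{enumerate}
The manifold $M$ is obtained by gluing finite covers of $N$ and of its mirror image along some of their boundary components.
\end{theorem}

Let $\alpha=1.3056\ldots$ be the Hausdorff dimension of the Apollonian gasket \cite{VW}. A suitable choice of $N$ gives the following.

\begin{corollary}\label{cor-main}
For every $\epsilon>0$ there is a compact acylindrical manifold $M$ such that $M_\geod$ is not a critical point of $\delta$ and
$$\delta(M_\geod)>2-\epsilon,\qquad D(M)\leq\inf_{\CC(M)}\delta<\alpha+\epsilon.$$
In particular, $\lambda_0(M_\geod)$ can be arbitrarily small while another convex cocompact structure on $M$ has $\lambda_0>0.9$.
\end{corollary}

So the conjecture fails, and its spectral form fails even if one allows a multiplicative constant. The critical point statement of Theorem \ref{th-DSV} also fails without the symmetry hypothesis. The table compares the two settings.

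\begin{center}
\begin{tabular}{|c|c|}
\hline
Quasi-Fuchsian setting & Acylindrical setting\\
\hline
Fuchsian structures minimise & $M_\geod$ minimises\\
the volume of the convex core. & the volume of the convex core \cite{Storm}.\\
\hline
They are critical points of $\delta$. & Critical in the symmetric case \cite{DSV},\\
 & but not in general (Theorem \ref{th-main}).\\
\hline
They minimise $\delta$ \cite{Bowen79}. & $\delta(M_\geod)-D(M)$ can exceed $0.69$\\
 & (Corollary \ref{cor-main}).\\
\hline
\end{tabular}
\end{center}

Our starting point is the method of O.~Glorieux \cite{Glorieux} for the critical exponent of globally hyperbolic anti-de Sitter manifolds. There the exponent is governed by typical closed geodesics, in two ways. First, the convexity of the Manhattan curve of M.~Burger \cite{Burger} bounds it from below in terms of the geodesic stretch. Second, a deformation which lengthens typical geodesics makes it drop, provided that the remaining geodesics grow at a smaller rate. We build manifolds in which the dominant growth comes from a flexible subgroup, and apply both principles to them. The proof has three ingredients.
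\begin{itemize}
\item The inequality between critical exponent and geodesic stretch, which gives an estimate at critical points that is uniform over all groups.
\item Subgroup separability, which surrounds a Schottky group by large covers of $N$.
\item A semicontinuity lemma for Hausdorff dimension, which controls the contribution of these covers.
\end{itemize}

\paragraph{Sketch of proof of Theorem \ref{th-main}.}
The fundamental group of the double of $N$ contains a Schottky group $\G$ whose exponent is close to $2$. The lifts of $\partial N$ which miss the convex hull of $\G$ bound round discs, and these discs fill almost all of the sphere. We enlarge $\G$ to groups $\G_n$ with totally geodesic boundary, in such a way that the outermost discs eventually become components of the domain of discontinuity of $\G_n$. A Beltrami coefficient supported in these discs then deforms both $\G$ and $\G_n$.

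We show that the exponent of the deformed $\G_n$ is asymptotically at most the larger of two numbers: the exponent of the deformed $\G$, and $\delta(N_\geod)$. A Schottky group can be deformed until its exponent is less than $1$, and this gives the second assertion. For the third, we lengthen the typical geodesics of $\G$. The exponent of $\G$ drops at first order, and the uniform estimate transfers this to $\G_n$.

\bigskip

Section 2 reduces upper bounds on dimension to the study of rescaled limits. Section 3 deals with the geodesic stretch. Section 4 contains the separability argument and two families of examples. Section 5 proves the approximation theorem and deduces the results above.

\section{From limit sets to weak tangents}

We first collect the facts about Kleinian groups that we use. We then prove the lemma which provides our upper bounds on dimension.

\subsection{Convex cocompact groups}

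Let $\G<\PSL_2(\mathbb C)$ be torsion-free, non-elementary and convex cocompact. We write $\Lambda(\G)$ for its limit set and $\Omega(\G)$ for its domain of discontinuity, which we assume non-empty. Let $\C(T)$ be the set of primitive unoriented closed geodesics of $\Hyp/\G$ of length at most $T$. Then \cite{Sullivan79,Tukia,Roblin}
\begin{equation}\label{eq-delta}
\delta(\G)=\HDim\Lambda(\G)=\lim_{T\to\infty}\frac1T\log\Card\C(T)<2.
\end{equation}
Moreover $\lambda_0(\Hyp/\G)$ equals $\delta(\G)(2-\delta(\G))$ if $\delta(\G)\geq1$, and equals $1$ otherwise \cite{Sullivan87}.

For a Beltrami coefficient $\mu$ with $\|\mu\|_\infty<1$, let $f^\mu$ be the quasiconformal homeomorphism of $\Sph$ with coefficient $\mu$ which fixes $0,1,\infty$. If $\mu$ is $\G$-invariant, then $\G^\mu=f^\mu\G(f^\mu)^{-1}$ is convex cocompact and its quotient is homeomorphic to $\Hyp/\G$. The elements of $\G^{t\mu}$ depend holomorphically on $t$ \cite{AB}. The critical exponent is real analytic along real analytic families of convex cocompact representations \cite{BCLS}.

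We also use two compactness properties \cite{LV}. Suppose that a sequence of uniformly quasiconformal maps sends triples converging to three distinct points to triples converging to three distinct points. Then a subsequence converges uniformly to a quasiconformal map. If the Beltrami coefficients converge almost everywhere, their limit is the coefficient of the limit map.

\subsection{Semicontinuity of dimension}

\begin{definition}
Let $(E_n)$ be a sequence of non-empty compact subsets of $\Sph$. A \emph{weak tangent} of $(E_n)$ is a Hausdorff limit of sets $g_kE_{n_k}$, where $n_k\to\infty$ and the $g_k$ are Möbius transformations.
\end{definition}

The next lemma is a version, for sequences, of a familiar argument about the microsets of H.~Furstenberg \cite{Furstenberg}.

\begin{lemma}\label{lem-semi}
If every weak tangent of $(E_n)$ has Hausdorff dimension at most $s$, then $\limsup\HDim E_n\leq s$.
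\end{lemma}

\begin{proof}
Fix $\sigma>s$. We claim that the following holds for all large $n$: for every closed disc $D\subset\mathbb C$, of radius $r$, the set $E_n\cap D$ is covered by finitely many discs whose radii satisfy $\sum r_i^\sigma\leq r^\sigma/2$.

Otherwise there are $n_k\to\infty$ and discs $D_k$ for which this fails. Let $g_k$ be a similarity sending $D_k$ to the closed unit disc $\overline{\mathbb D}$. After extraction, $g_kE_{n_k}$ converges to a weak tangent $E$. As $\HDim E<\sigma$, the compact set $E\cap\overline{\mathbb D}$ is covered by finitely many open discs with $\sum r_i^\sigma\leq1/2$. For large $k$ these discs cover $g_kE_{n_k}\cap\overline{\mathbb D}$, a contradiction.

Applying the claim $j$ times, we cover $E_n\cap D$ by discs with $\sum r_i^\sigma\leq2^{-j}r^\sigma$. Hence $\HDim E_n\leq\sigma$.
\end{proof}

\section{Geodesic stretch}

In this section $\G$ is as in Section 2.1, and $\mu$ is a $\G$-invariant Beltrami coefficient supported in $\Omega(\G)$, with $\|\mu\|_\infty\leq1$. For $t$ in the unit disc we put $\delta(t)=\delta(\G^{t\mu})$. If $c$ is a closed geodesic of $\Hyp/\G$, we write $\ell_t(c)$ for the length of the corresponding geodesic of $\Hyp/\G^{t\mu}$.

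\subsection{A uniform estimate at critical points}

The length $\ell_t(c)$ is the logarithm of the modulus of a multiplier which depends holomorphically on $t$. It is therefore a positive harmonic function of $t$. So is
$$I_T(t)=\frac{\sum_{c\in\C(T)}\ell_t(c)}{\sum_{c\in\C(T)}\ell_0(c)},$$
and $I_T(0)=1$. By Harnack's inequality, every sequence $T_k\to\infty$ has a subsequence along which $I_{T_k}$ converges locally uniformly. We call any such limit $I$ a \emph{geodesic stretch}. It is positive and harmonic, and $I(0)=1$.

The inequality below expresses that the Manhattan curve of the pair $(\G,\G^{t\mu})$ lies above its tangent at $(\delta(0),0)$; compare \cite{Burger} and \cite[Section 3]{Glorieux}. We give a direct proof. Harmonic functions of the parameter were used in a similar way in \cite{Ransford}.

\begin{proposition}\label{pr-stretch}
For $|t|<1$ we have $\delta(t)\,I(t)\geq\delta(0)$. Consequently $d\delta(0)=-\delta(0)\,dI(0)$.
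\end{proposition}

\begin{proof}
The mean of $\ell_t$ over $\C(T)$ is at most $T\,I_T(t)$. Let $\eta>0$. By Markov's inequality, a proportion at least $\eta/(1+\eta)$ of the elements of $\C(T)$ satisfy $\ell_t(c)\leq(1+\eta)T\,I_T(t)$. Applying \eqref{eq-delta} to both groups along the sequence $T_k$, we get $(1+\eta)I(t)\delta(t)\geq\delta(0)$. Now let $\eta\to0$. The smooth function $\delta I$ thus has a minimum at $0$, which gives the formula for the differential.
\end{proof}

\begin{corollary}\label{cor-uniform}
If $d\delta(0)=0$, then $\displaystyle\delta(t)\geq\frac{\delta(0)}{1+4|t|^2}$ for $|t|\leq1/2$.
\end{corollary}

\begin{proof}
Write $I(t)=1+\re\sum_{k\geq1}a_kt^k$. Positivity of $I$ gives $|a_k|\leq2$, and Proposition \ref{pr-stretch} gives $a_1=0$. Hence $I(t)\leq1+2|t|^2/(1-|t|)\leq1+4|t|^2$.
\end{proof}

What matters is that this bound involves no constant depending on $\G$.

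\subsection{Lengthening typical geodesics}

We need the equidistribution of closed geodesics.

\begin{theorem}\cite{Bowen72,Roblin}\label{th-equi}
Consider the normalised arc length measure on the union of the geodesics of $\C(T)$, each taken with both orientations. As $T\to\infty$, it converges weakly to a probability measure $m$ on the unit tangent bundle of $\Hyp/\G$. The support of $m$ is the set of vectors whose geodesic has both endpoints in $\Lambda(\G)$.
\end{theorem}

The role played by earthquakes in \cite{Glorieux} is taken here by stretching across a plane. This lengthens every geodesic which crosses the plane and shortens none, to first order.

\begin{proposition}\label{pr-circle}
Suppose that $\Omega(\G)$ is connected and contains a round circle with limit points on both sides. Let $A\subset\Omega(\G)$ be a closed round disc disjoint from its other $\G$-translates. Then there is a $\G$-invariant coefficient $\mu$, supported in $\G A$ and with $\|\mu\|_\infty=1$, such that
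$$\frac{d}{dt}\Big|_{t=0}\delta(\G^{t\mu})<0\qquad(t\text{ real}).$$
\end{proposition}

\begin{proof}
Conjugate $\G$ so that the circle is $\{|z|=1\}$ and $\infty\notin\Lambda(\G)$. For a primitive closed geodesic $c$, define a $\G$-invariant holomorphic quadratic differential on $\Omega(\G)$ by
$$q_c(z)=\sum_{\{\xi,\eta\}}\frac{(\xi-\eta)^2}{(z-\xi)^2(z-\eta)^2},$$
where the sum runs over the pairs of endpoints of the lifts of $c$.

Recall the classical variation formula \cite{Gardiner}. If $\mu$ is invariant under $z\mapsto kz$, with $|k|>1$, then the derivative of $\log k$ in the direction $\mu$ is $\frac1\pi\int_{1<|z|<|k|}\mu(z)z^{-2}\,dx\,dy$. Unfolding the sum defining $q_c$, we obtain
\begin{equation}\label{eq-gardiner}
\frac{d}{dt}\Big|_{t=0}\ell_t(c)=\frac1\pi\re\int_{\Omega(\G)/\G}\mu\,q_c,
\qquad
\int_{\Omega(\G)/\G}|q_c|\leq2\pi\,\ell_0(c).
\end{equation}
Hence the differentials $q_T=\sum_{\C(T)}q_c\big/\sum_{\C(T)}\ell_0(c)$ are bounded in $L^1(\Omega(\G)/\G)$. Along a sequence $T_k\to\infty$ they converge locally uniformly to a holomorphic differential $q$.

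We show that $q\neq0$ by integrating $zq_c(z)$ over the unit circle. A lift with both endpoints on the same side contributes nothing. A lift with $|\xi|<1<|\eta|$ contributes the residue $(\eta+\xi)/(\eta-\xi)$, whose real part is
$$\frac{|\eta|^2-|\xi|^2}{|\eta-\xi|^2}\geq\frac{|\eta|-|\xi|}{|\eta|+|\xi|}\geq\kappa.$$
Here $\kappa>0$ depends only on $\G$, because the limit set avoids the circle. Let $\Pi$ be the plane bounded by the circle, and let $n(c)$ be the number of lifts of $c$ which cross $\Pi$. We have shown that
$$\re\frac1{2\pi i}\oint_{|z|=1}z\,q_T(z)\,dz\geq\kappa\,\frac{\sum_{\C(T)}n(c)}{\sum_{\C(T)}\ell_0(c)}.$$
Consider the unit vectors of $\Hyp$ whose geodesic crosses $\Pi$ transversally at a time in $(-1,1)$, and let $\mathcal O$ be their projection to the quotient. This set is open and meets the support of $m$. With either orientation, $c$ spends a time at most $2n(c)$ in $\mathcal O$. By Theorem \ref{th-equi}, the lower limit of the right-hand side is at least $\kappa\,m(\mathcal O)/2>0$. So $q\neq0$, and the zeros of $q$ are isolated since $\Omega(\G)$ is connected.

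Take $\mu=\bar q/|q|$ on $\G A$ and $\mu=0$ elsewhere. Extract a further subsequence of $(T_k)$ defining a geodesic stretch $I$. By \eqref{eq-gardiner}, the derivative of $I$ at $0$ in the real direction is $\frac1\pi\int_A|q|>0$. Proposition \ref{pr-stretch} concludes the proof.
\end{proof}

\section{Geometric background}

Fix $N$ as in Theorem \ref{th-main} and put $\delta_N=\delta(N_\geod)\in[1,2)$. Let $W<\PSL_2(\mathbb C)$ be the fundamental group of the double of $N$. It is a torsion-free cocompact lattice.

\subsection{Walls and cells}

The lifts of $\partial N$ to $\Hyp$ are called \emph{walls}. They form a locally finite family of planes, and the distance between two distinct walls is bounded below. The closures of the complementary regions are called \emph{cells}. The stabiliser in $W$ of a wall or of a cell acts cocompactly on it. Each cell is isometric to the universal cover of $N$, so its boundary at infinity has dimension $\delta_N$.

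Let $C$ be a convex union of cells. The components of $\Hyp\setminus C$ are half-spaces bounded by walls. The open round discs which they determine at infinity are the \emph{holes} of $C$. The boundary at infinity $\partial_\infty C$ is the complement of the union of the holes. If $z$ lies in a hole, its \emph{foot} is its orthogonal projection to the wall bounding that hole.

Let $\pi_F$ be the orthogonal projection to a wall $F$. It is $1$-Lipschitz, and there is a constant $c>0$, depending only on $N$, with the following standard properties.
\begin{itemize}
\item[(P1)] If $d(\pi_Fx,\pi_Fy)\geq c$, then the segment $[x,y]$ comes within distance $c$ of $F$.
\item[(P2)] If a convex set $V$ meets $F$, then $\pi_F(V)$ lies within distance $c$ of $V$.
\item[(P3)] If $F'\neq F$ is another wall, then $\pi_F(F')$ has diameter at most $c$.
\end{itemize}
The last two together give:
\begin{itemize}
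\item[(P4)] If a convex set $V$ meets two distinct walls $F$ and $F'$, then $\pi_F(F')$ lies within distance $2c$ of $V$.
\end{itemize}

\subsection{Separability}

We use the following theorem of I.~Agol, which builds on work of D.~Wise and of J.~Kahn and V.~Markovic.

\begin{theorem}\cite{Agol}\label{th-agol}
Every closed hyperbolic 3-manifold has a finite cover which fibres over the circle. Every finitely generated subgroup of its fundamental group is an intersection of subgroups of finite index.
\end{theorem}

Suppose that a finitely generated subgroup $H<W$ acts cocompactly on a closed set $Z\subset\Hyp$, and let $L>0$. The elements $g\in W$ with $d(Z,gZ)<L$ form finitely many double cosets of $H$. Hence there is a subgroup $W'\supset H$, of finite index in $W$, such that
\begin{equation}\label{eq-sep}
d(Z,gZ)\geq L\quad\text{for all }g\in W'\setminus H.
\end{equation}
This geometric use of separability is due to P.~Scott \cite{Scott}. The next proof applies it twice, with a ping-pong argument in the style of \cite{Gitik,BakerCooper} in between.

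\begin{proposition}\label{pr-cover}
Let $\G<W$ be a non-elementary convex cocompact subgroup. Let $K$ be the convex hull of $\Lambda(\G)$ in $\Hyp$, and let $\F$ be the set of walls which meet $K$. For every $n\geq1$ there is a subgroup $W_n\supset\G$, of finite index in $W$, such that the family $\F_n=W_n\F$ has the following properties.
\begin{itemize}
\item[(a)] $d(K,gK)\geq n$ for all $g\in W_n\setminus\G$.
\item[(b)] A wall of $\F_n$ at distance less than $n$ from $K$ belongs to $\F$.
\item[(c)] Two distinct walls of $\F_n$ at distance less than $n$ from each other meet a common translate $gK$, with $g\in W_n$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $L=n+6c$. Apply \eqref{eq-sep} to $\G$ and $K$, obtaining a subgroup $W'$. Form a bipartite graph whose vertices are the walls and the $W'$-translates of $K$, a translate being joined to each wall that it meets. Let $\mathcal G$ be the connected component of $K$, let $H$ be the stabiliser of $\mathcal G$ in $W'$, and let $Z\subset\Hyp$ be the union of the vertices of $\mathcal G$.

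An element of $W'$ which sends one vertex of $\mathcal G$ to another belongs to $H$. So $H$ contains $\G$ and the $W'$-stabilisers of the walls in $\F$, and the vertices of $\mathcal G$ are the $H$-translates of $K$ and of these walls. Since $\F/\G$ is finite, $H$ acts cocompactly on the closed connected set $Z$. In particular $H$ is finitely generated.

\medskip
\emph{Claim.} Let $V_0,\dots,V_k$ be a shortest path in $\mathcal G$. If $V_i$ is a wall for some $0<i<k$, then $d(V_0,V_k)\geq n$.
\medskip

Fix $x\in V_0$. We show by induction that, for each wall $V_i$ with $i\geq1$, the point $\pi_{V_i}(x)$ lies within distance $3c$ of $V_{i-1}$. The first such wall is $V_1$ or $V_2$, and we use (P2) or (P4) respectively.

Assume the statement for $V_i$, where $i+2\leq k$, and put $y=\pi_{V_{i+2}}(x)$. By (P4), $\pi_{V_i}(y)$ is within $2c$ of $V_{i+1}$. The sets $V_{i-1}$ and $V_{i+1}$ are distinct translates of $K$, so they are at distance at least $L$. Therefore
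$$d(\pi_{V_i}x,\pi_{V_i}y)\geq L-5c\geq c.$$
By (P1), some $z\in[x,y]$ is within $c$ of $V_i$. As $y=\pi_{V_{i+2}}(z)$, the point $y$ is within $c$ of $\pi_{V_{i+2}}(V_i)$. By (P4) it is within $3c$ of $V_{i+1}$, which completes the induction.

Now let $x'\in V_k$, and let $V_i$ be a wall with $0<i<k$. Reversing the path shows that $\pi_{V_i}(x')$ is within $3c$ of $V_{i+1}$. Hence $d(x,x')\geq d(\pi_{V_i}x,\pi_{V_i}x')\geq L-6c=n$, and the claim is proved.

\medskip
Apply \eqref{eq-sep} to $H$ and $Z$, and let $W_n$ be the intersection of the resulting subgroup with $W'$. Property (a) holds because $W_n\subset W'$. Every wall of $\F_n$ is a vertex of some $g\mathcal G$ with $g\in W_n$, and distinct $W_n$-translates of $Z$ are at distance at least $L$. So in (b) the wall is a vertex of $\mathcal G$, and in (c) we may translate both walls into $\mathcal G$. By the claim, a shortest path joining the two sets under consideration has no wall in its interior. It therefore has length $1$ in case (b), and length $2$ in case (c).
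\end{proof}

\subsection{Examples}

The first family of examples supplies the flexible subgroup. The second supplies a manifold $N$ with small exponent.

\subsubsection{Schottky subgroups of large dimension}

L.~Bowen \cite{LBowen} showed that closed hyperbolic 3-manifold groups contain Schottky subgroups of dimension close to $2$, and such subgroups were combined with separability in \cite{LLR}. We include a short proof from Theorem \ref{th-agol}, and add the circle required by Proposition \ref{pr-circle}.

\begin{proposition}\label{pr-schottky}
For every $\epsilon\in(0,1)$ there is a Schottky group $\G<W$ such that $\delta(\G)>2-\epsilon$ and $\Omega(\G)$ contains a round circle with limit points on both sides.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the fibre subgroup of a finite cover of $\Hyp/W$ which fibres over the circle, and let $\Sigma'=[\Sigma,\Sigma]$. Then $\Hyp/\Sigma'$ is a regular cover of a closed manifold with polycyclic, hence amenable, deck group. Thus $\lambda_0(\Hyp/\Sigma')=0$ \cite{Brooks}.

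Choose on $\Hyp/\Sigma'$ a compactly supported function with Rayleigh quotient less than $\epsilon$. Its support lies in a compact connected submanifold. This submanifold lifts homeomorphically to $\Hyp/\G_0$, where $\G_0<\Sigma'$ is the image of its fundamental group. So $\lambda_0(\Hyp/\G_0)<\epsilon$.

The group $\G_0$ is finitely generated and has infinite index in $\Sigma$. It is therefore free, and it is convex cocompact by \cite{ScottSwarup}. By \cite{Maskit} it is a Schottky group. The formula for $\lambda_0$ gives $\delta(\G_0)>2-\epsilon$.

Take a closed round disc $U$ in the interior of a Schottky fundamental domain of $\G_0$. As $W$ is a lattice, it contains a loxodromic element with both fixed points in the interior of $U$. A high power $g$ of this element maps the exterior of a round disc $D$ onto a round disc $D'$, where $D$ and $D'$ have disjoint closures contained in the interior of $U$. Then $\G=\langle\G_0,g\rangle$ is a Schottky group, and $\delta(\G)\geq\delta(\G_0)$. The circle $\partial U$ lies in $\Omega(\G)$ and separates the fixed points of $g$ from $\Lambda(\G_0)$.
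\end{proof}

\subsubsection{Truncated tetrahedra}

The next statement is an instance of the continuity phenomena studied by C.~McMullen \cite{McMullen}. We deduce it from Lemma \ref{lem-semi}.

\begin{proposition}\label{pr-apollonian}
For every $\epsilon>0$ there is a compact orientable hyperbolic 3-manifold $N$ with non-empty totally geodesic boundary such that $\delta(N_\geod)<\alpha+\epsilon$.
\end{proposition}

\begin{proof}
We work in the Klein model. Let $v$ range over $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$ and $(-1,-1,1)$. For $1/\sqrt3<\rho<1$, the inequalities
$$-\rho\leq x\cdot v\leq1/\rho$$
define a compact truncated tetrahedron. Its four hexagonal faces, in the planes $x\cdot v=-\rho$, meet one another at the angle whose cosine is $(1+\rho^2)/(3-\rho^2)$. They meet the four triangular faces, in the planes $x\cdot v=1/\rho$, orthogonally.

For $m\geq4$, choose $\rho=\rho_m$ so that this angle is $\pi/m$, and call the polyhedron $\Delta_m$. Let $G_m$ be the group generated by the reflections in the hexagonal faces, and let $\Lambda_m$ be its limit set. The union $G_m\Delta_m$ is convex with totally geodesic boundary. Its quotient by an orientation-preserving torsion-free subgroup of finite index is a manifold $N$ with limit set $\Lambda_m$. By Lemma \ref{lem-semi}, it suffices to show that each weak tangent $E=\lim g_m\Lambda_m$ has dimension at most $\alpha$. We omit subsequences from the notation, and we allow $g_m$ to reverse orientation.

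We may assume that $E$ has at least three points. Choose triples in $\Lambda_m$ whose images converge to three distinct points of $E$. The centres $p_m$ of the corresponding ideal triangles lie in $G_m\Delta_m$, and $g_mp_m$ is bounded. Composing $g_m$ with an element of $G_m$, we arrange that $p_m\in\Delta_m$.

As $m\to\infty$ we have $\rho_m\to1$, and $\Delta_m$ tends to the regular ideal octahedron. The generators of $G_m$ tend to those of the Apollonian group. Each disc of the Apollonian packing is therefore a limit of components of $\Sph\setminus\Lambda_m$. If $(p_m)$ is bounded, then so is $(g_m)$, and $E$ lies in a Möbius image of the Apollonian gasket.

Otherwise we may assume, by symmetry, that $p_m=x=(x_1,x_2,x_3)$ tends to $(0,0,1)$. The defining inequalities give $|x_1-x_2|\leq\rho-x_3$ and $|x_1+x_2|\leq1/\rho-x_3$. Hence $1-\rho$, $x_1$ and $x_2$ are all $O(1-x_3)$. For $v=(1,1,1)$ and for $v=(-1,-1,1)$, the distance $d$ from $x$ to the plane $x\cdot v=1/\rho$ then satisfies
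$$\sinh d=\frac{1-\rho\,x\cdot v}{\sqrt{3\rho^2-1}\,\sqrt{1-|x|^2}}=O(\sqrt{1-x_3})\longrightarrow0.$$
These two planes bound disjoint half-spaces whose open discs at infinity miss $\Lambda_m$. The images of these discs under $g_m$ converge to the two sides of one circle. So $E$ is contained in a circle.
\end{proof}

\section{Approximation theorem}

Let $\G<W$ be a non-elementary convex cocompact subgroup with $\Omega(\G)\neq\emptyset$, and let $K$ and $\F$ be as in Proposition \ref{pr-cover}. Let $C$ be the union of the cells which meet $K$. It is convex and $\G$-invariant, and the walls in its interior are those of $\F$. Its holes are contained in $\Omega(\G)$.

\begin{lemma}\label{lem-residual}
The set $\partial_\infty C\setminus\Lambda(\G)$ has dimension at most $\delta_N$. In particular, the holes of $C$ have full measure in $\Sph$.
\end{lemma}

\begin{proof}
Consider a ray from a point of $K$ to $\xi\in\partial_\infty C$. If it crosses infinitely many walls, then these walls converge to $\xi$, by local finiteness. Each of them meets $K$, so $\xi\in\Lambda(\G)$. Otherwise $\xi$ lies in the boundary at infinity of a cell, and there are countably many cells. The last assertion follows since $\delta(\G)$ and $\delta_N$ are less than $2$.
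\end{proof}

\begin{definition}
A $\G$-invariant Beltrami coefficient $\mu$ is \emph{admissible} if $\|\mu\|_\infty<1$ and $\mu$ vanishes outside $\G A$, for some compact subset $A$ of the union of the holes of $C$.
\end{definition}

\begin{theorem}\label{th-approx}
For all large $n$ there are convex cocompact groups $\G_n$, with $\G<\G_n<W$, which have the following properties.
\begin{enumerate}
\item The convex core $M_n$ of $\Hyp/\G_n$ has non-empty totally geodesic boundary. It is a union of finite covers of $N$ and of its mirror image.
\item Let $\mu$ be admissible. For large $n$, the coefficient $\mu|_{\G A}$ extends to a $\G_n$-invariant coefficient $\mu_n$ vanishing outside $\G_nA$, and
$$\limsup_{n\to\infty}\delta(\G_n^{\mu_n})\leq\max\big(\delta(\G^\mu),\delta_N\big).$$
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The groups.} Take $W_n$ and $\F_n$ from Proposition \ref{pr-cover}. Cut $\Hyp$ along all the walls which do not belong to $\F_n$. None of them meets $K$. Let $C_n$ be the closure of the piece containing $K$, and let $\G_n$ be its stabiliser in $W_n$.

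The set $C_n$ is a convex union of cells, and $K$ lies in its interior. Two $W_n$-translates of $C_n$ are equal or have disjoint interiors. There are finitely many $W_n$-orbits of cells, each with cocompact stabiliser, so $\G_n$ acts cocompactly on $C_n$. Thus $\G_n$ is convex cocompact, it contains $\G$, and its limit set is $\Lambda_n=\partial_\infty C_n$.

A boundary wall of $C$ is not in $\F$. If it is at distance less than $n$ from $K$, then by (b) it is not in $\F_n$, and so it is a boundary wall of $C_n$. Hence each hole of $C$ is a hole of $C_n$ for all large $n$. In particular $C_n\neq\Hyp$, and $M_n=C_n/\G_n$ satisfies the first assertion.

\medskip
\emph{The coefficients.} The feet of the points of $A$ form a compact set, so they lie within some distance $b$ of $K$. Let $n>2b$. Then $\G A$ lies in holes of $C_n$, with the same feet. By equivariance, for $g\in\G_n$,
\begin{equation}\label{eq-foot}
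z\in g\G A\quad\Longrightarrow\quad\text{the foot of $z$ on $\partial C_n$ is within distance $b$ of }gK.
\end{equation}
If $g\G A$ meets $\G A$, then $d(K,gK)\leq2b$, and so $g\in\G$ by (a). We may therefore define $\mu_n$ as $g_*\mu$ on $g\G A$, for each $g\in\G_n$, and as $0$ elsewhere. It is $\G_n$-invariant and has the same norm as $\mu$.

\medskip
\emph{The weak tangents.} Put $f_n=f^{\mu_n}$, so that $f_n(\Lambda_n)$ is the limit set of $\G_n^{\mu_n}$. By Lemma \ref{lem-semi}, it is enough to bound the dimension of a weak tangent $E=\lim g_nf_n(\Lambda_n)$. We again omit subsequences, and we may assume that $E$ has at least three points.

Choose triples in $\Lambda_n$ whose images under $g_nf_n$ converge to three distinct points. Let $x_n\in C_n$ be the centres of the corresponding ideal triangles. Suppose that $h_n\in W$ are such that $h_nx_n$ is bounded. Then the images of our triples under $h_n$ subconverge to three distinct points. So the maps
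$$\Phi_n=g_nf_nh_n^{-1},$$
whose Beltrami coefficients are $(h_n)_*\mu_n$, subconverge uniformly to a quasiconformal map $\Phi$. Moreover $E=\Phi(\lim h_n\Lambda_n)$. After extraction, one of the following two cases occurs.

\medskip
\emph{First case: $d(x_n,\G_nK)$ is bounded.} As $K/\G$ is compact, we can choose $h_n\in\G_n$. Then $h_n\Lambda_n=\Lambda_n$ and $(h_n)_*\mu_n=\mu_n$. Each hole of $C$ is eventually a hole of $C_n$, so $\lim\Lambda_n\subset\partial_\infty C$.

Let $z$ lie in a hole of $C$, with foot $p$, and let $n>d(p,K)+b$. By \eqref{eq-foot} and (a), the point $z$ cannot lie in $g\G A$ with $g\in\G_n\setminus\G$. Hence $\mu_n(z)=\mu(z)$. By Lemma \ref{lem-residual}, $\mu_n\to\mu$ almost everywhere. Thus $\Phi$ is $f^\mu$ followed by a Möbius transformation, and $E$ is contained in a Möbius image of
$$f^\mu(\partial_\infty C)=\Lambda(\G^\mu)\cup f^\mu\big(\partial_\infty C\setminus\Lambda(\G)\big).$$
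The set $\Omega(\G)\setminus\G A$ is open, it contains $\partial_\infty C\setminus\Lambda(\G)$, and $f^\mu$ is conformal on it. By Lemma \ref{lem-residual} again, $\HDim E\leq\max(\delta(\G^\mu),\delta_N)$.

\medskip
\emph{Second case: $d(x_n,\G_nK)\to\infty$.} Fix $R>0$. We claim that, for large $n$, the ball $B(x_n,R)$ meets at most one wall interior to $C_n$.

Suppose that it meets two such walls $F\neq F'$, and that $n>2R$. Both belong to $\F_n$, so by (c) they meet a common translate $gK$, with $g\in W_n$. This translate meets $C_n$ and lies in the interior of $gC_n$, so $g\in\G_n$. By (P4), the set $\pi_F(F')$ is within $2c$ of $gK$, and also within $2c$ of the ball. Hence $d(x_n,\G_nK)\leq R+4c$, which is false for large $n$. This proves the claim.

Since $W$ is cocompact, we can choose $h_n\in W$ with $h_nx_n$ bounded. By a diagonal extraction, each cell is either contained in $h_nC_n$ for all large $n$, or not contained in it for all large $n$. Let $C'$ be the union of the cells of the first kind. It is non-empty and convex. By the claim it has at most one interior wall, so it consists of one or two cells, and $\HDim\partial_\infty C'=\delta_N$. Each hole of $C'$ is eventually a hole of $h_nC_n$, so $\lim h_n\Lambda_n\subset\partial_\infty C'$.

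Let $z$ lie in a hole of $C'$, with foot $p$. The point $h_n^{-1}p$ stays at bounded distance from $x_n$, so its distance to $\G_nK$ tends to infinity. By \eqref{eq-foot}, $(h_n)_*\mu_n$ vanishes at $z$ for large $n$. The holes of $C'$ have full measure, so $\Phi$ is a Möbius transformation. Therefore $\HDim E\leq\delta_N$.
\end{proof}

We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem \ref{th-main}]
We may assume that $\epsilon<2-\delta_N$. Let $\G$ be given by Proposition \ref{pr-schottky}, so that
$$\delta(\G)>2-\epsilon>\delta_N.$$
Let $\G_n$ and $M_n$ be given by Theorem \ref{th-approx}. Then $\Hyp/\G_n$ is the structure $(M_n)_\geod$. We check that $M=M_n$ has the three required properties for all large $n$.

\medskip
1. Since $\G<\G_n$, we have $\delta(\G_n)\geq\delta(\G)>2-\epsilon$.

\medskip
2. Any two Schottky groups of the same rank are quasiconformally conjugate \cite{Chuckrow}, and those defined by very small circles have exponent less than $1$. So there is a $\G$-invariant coefficient $\nu$ with $\delta(\G^\nu)<1$.

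Exhaust the union of the holes of $C$ by an increasing sequence of compact sets $A_j$. The coefficients $\nu\,\mathbf 1_{\G A_j}$ are admissible. They tend to $\nu$ almost everywhere, by Lemma \ref{lem-residual}, so the corresponding groups converge to $\G^\nu$. By continuity of the exponent, one of these coefficients, say $\mu$, satisfies $\delta(\G^\mu)<1\leq\delta_N$. By Theorem \ref{th-approx}, for large $n$ the point of $\CC(M_n)$ defined by $\G_n^{\mu_n}$ has exponent less than $\delta_N+\epsilon$.

\medskip
3. The domain of discontinuity of a Schottky group is connected. Apply Proposition \ref{pr-circle} to a small closed disc $A$ in a hole of $C$. We obtain a coefficient $\mu$ such that $t\mu$ is admissible for $|t|<1$ and, for some $a>0$,
$$\delta(\G^{t\mu})=\delta(\G)-at+o(t)\qquad(t\text{ real}).$$
As $\delta(\G)>\delta_N$, we can fix $t\in(0,1/2)$ so small that
$$\max\big(\delta(\G^{t\mu}),\delta_N\big)<\frac{\delta(\G)}{1+4t^2}.$$
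Let $\mu_n$ be the extension of $\mu$ constructed above; the extension of $t\mu$ is then $t\mu_n$. For large $n$, Theorem \ref{th-approx} gives
$$\delta(\G_n^{t\mu_n})<\frac{\delta(\G)}{1+4t^2}\leq\frac{\delta(\G_n)}{1+4t^2}.$$
By Corollary \ref{cor-uniform}, applied to $\G_n$, the function $s\mapsto\delta(\G_n^{s\mu_n})$ has non-zero differential at $s=0$. The family $\G_n^{s\mu_n}$ is a holomorphic disc in $\CC(M_n)$ centred at $(M_n)_\geod$. This point is therefore not critical for $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Apply Proposition \ref{pr-apollonian} and then Theorem \ref{th-main}, each with $\epsilon/2$. For the spectral statement, take $\epsilon$ with $\alpha+\epsilon<1.31$. Then $\lambda_0(M_\geod)<2\epsilon$, whereas a structure with $\delta<1.31$ has $\lambda_0>1.31\times0.69>0.9$.
\end{proof}

The construction gives no bound on the size of $M$, and it does not locate the infimum of $\delta$. We do not know whether the constant $\alpha$ in Corollary \ref{cor-main} can be lowered.

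\begin{thebibliography}{99}
\small

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

\bibitem{AB} L.~Ahlfors and L.~Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. 72 (1960).

\bibitem{BakerCooper} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).

\bibitem{LBowen} L.~Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem{Bowen72} R.~Bowen, \emph{Periodic orbits for hyperbolic flows}, Amer. J. Math. 94 (1972).

\bibitem{Bowen79} R.~Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IHÉS 50 (1979).

\bibitem{Bridgeman} M.~Bridgeman, \emph{Hausdorff dimension and the Weil--Petersson extension to quasifuchsian space}, Geom. Topol. 14 (2010).

\bibitem{BCLS} M.~Bridgeman, R.~Canary, F.~Labourie and A.~Sambarino, \emph{The pressure metric for Anosov representations}, Geom. Funct. Anal. 25 (2015).

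\bibitem{BCS} M.~Bridgeman, R.~Canary and A.~Sambarino, \emph{Bending, entropy and proper affine actions of surface groups}, arXiv:2602.20146.

\bibitem{Brooks} R.~Brooks, \emph{The bottom of the spectrum of a Riemannian covering}, J. Reine Angew. Math. 357 (1985).

\bibitem{Burger} M.~Burger, \emph{Intersection, the Manhattan curve, and Patterson--Sullivan theory in rank 2}, Int. Math. Res. Not. (1993).

\bibitem{CMT} R.~Canary, Y.~Minsky and E.~Taylor, \emph{Spectral theory, Hausdorff dimension and the topology of hyperbolic 3-manifolds}, J. Geom. Anal. 9 (1999).

\bibitem{Chuckrow} V.~Chuckrow, \emph{On Schottky groups with applications to Kleinian groups}, Ann. of Math. 88 (1968).

\bibitem{DSV} S.~Douba, A.~Sambarino and F.~Vargas Pallete, \emph{On local minimality of Hausdorff dimension for round limit sets}, arXiv:2610.20358.

\bibitem{Furstenberg} H.~Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

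\bibitem{Gardiner} F.~Gardiner, \emph{Schiffer's interior variation and quasiconformal mapping}, Duke Math. J. 42 (1975).

\bibitem{Gitik} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

\bibitem{Glorieux} O.~Glorieux, \emph{Counting closed geodesics in globally hyperbolic maximal compact AdS 3-manifolds}, Geom. Dedicata 188 (2017).

\bibitem{LLR} M.~Lackenby, D.~Long and A.~Reid, \emph{LERF and the Lubotzky--Sarnak conjecture}, Geom. Topol. 12 (2008).

\bibitem{LV} O.~Lehto and K.~Virtanen, \emph{Quasiconformal mappings in the plane}, Springer, 1973.

\bibitem{Maskit} B.~Maskit, \emph{A characterization of Schottky groups}, J. Analyse Math. 19 (1967).

\bibitem{McMullen} C.~McMullen, \emph{Hausdorff dimension and conformal dynamics I: strong convergence of Kleinian groups}, J. Differential Geom. 51 (1999).

\bibitem{Ransford} T.~Ransford, \emph{Variation of Hausdorff dimension of Julia sets}, Ergodic Theory Dynam. Systems 13 (1993).

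\bibitem{Roblin} T.~Roblin, \emph{Ergodicité et équidistribution en courbure négative}, Mém. Soc. Math. Fr. 95 (2003).

\bibitem{Scott} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem{ScottSwarup} P.~Scott and G.~Swarup, \emph{Geometric finiteness of certain Kleinian groups}, Proc. Amer. Math. Soc. 109 (1990).

\bibitem{Storm} P.~Storm, \emph{Minimal volume Alexandrov spaces}, J. Differential Geom. 61 (2002).

\bibitem{Sullivan79} D.~Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IHÉS 50 (1979).

\bibitem{Sullivan87} D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{Tukia} P.~Tukia, \emph{The Hausdorff dimension of the limit set of a geometrically finite Kleinian group}, Acta Math. 152 (1984).

\bibitem{VW} P.~Vytnova and C.~Wormell, \emph{Hausdorff dimension of the Apollonian gasket}, Invent. Math. 239 (2025).

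\end{thebibliography}

\end{document}
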